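\documentclass{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\cR}{\mathcal R}
\newcommand{\cD}{\mathcal D}
\newcommand{\cM}{\mathcal M}
\newcommand{\cW}{\mathcal W}
\newcommand{\dv}{\operatorname{div}}

\begin{document}

\title[Sharpness of the bound $5-4\alpha$]{The bound $5-4\alpha$ for Navier--Stokes equations with hyper-dissipation is sharp under smooth forcing}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $1<\alpha<\frac54$ and $0<d<5-4\alpha$. We construct a smooth force for which the solution of the Navier--Stokes equations with dissipation $(-\Delta)^\alpha$, started from rest, first breaks down on a Cantor set of Hausdorff dimension $d$. Thus, with smooth forcing, neither the Katz--Pavlovi\'c bound nor the Lions exponent can be lowered.
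\end{abstract}

\maketitle

\section{Introduction}

We consider the system
\begin{equation}\label{NS}
\partial_tu+u\cdot\nabla u+\nabla p=-(-\Delta)^\alpha u+f,\qquad \nabla\cdot u=0
\end{equation}
in $\R^3$. We call $f$ \emph{smooth} if $f\in C_c^\infty((0,\infty);H^\infty)$, where $H^\infty=\bigcap_kH^k(\R^3)$. Data in $H^\infty$ give a unique classical solution on a maximal interval $[0,T_*)$. If $T_*<\infty$, the \emph{singular set} consists of the points $x$ such that $u$ is unbounded near $(x,T_*)$.

For $\alpha\ge\frac54$ the energy identity prevents breakdown \cite{Lions}. For $\alpha=1$, Caffarelli, Kohn and Nirenberg \cite{CKN} bounded the dimension of the singular set by $1$. Katz and Pavlovi\'c \cite{KP} connected these facts by proving the bound $5-4\alpha$ for $1<\alpha<\frac54$; see also \cite{CDM,Oz}. They take $f=0$, but their method does not see a smooth force, whose part at frequency $2^j$ is $O(2^{-Nj})$ for every $N$. They pointed to two ways forward: to lower the dimension bound, or to lower the exponent $\frac54$. The exponent has since been improved by logarithms \cite{Tao1,BMR}, and by an amount depending on the data \cite{CH}.

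In the other direction, Scheffer \cite{Sch} obtained singular sets of dimension near $1$ for the Navier--Stokes inequality, and Tao \cite{Tao2} obtained blowup for an averaged equation. C\'ordoba, Mart\'inez-Zoroa and Zheng \cite{CMZ} proved forced blowup for small $\alpha$. In September 2026, OpenAI \cite{OAI} constructed a smoothly forced solution with $\alpha=1$ that blows up at one point. Lei and Ren \cite{LR1,LR2} have explained and simplified that proof, and \cite{LR2} reports an announcement by Alp\"oge and Buckmaster of unforced blowup for $\alpha=1$. We know of no published example of breakdown with a smooth force and $\alpha>1$.

We show that both ways forward are closed to any argument that tolerates a smooth force.

\begin{theorem}\label{main}
Let $1<\alpha<\frac54$ and $0<d<5-4\alpha$. There is a smooth force for which the solution of \eqref{NS} with $u(\cdot,0)=0$ breaks down in finite time, and its singular set is a self-similar Cantor set of Hausdorff dimension $d$.
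\end{theorem}

We make no claim about $f=0$ or about the endpoint $d=5-4\alpha$.

The proof is self-contained, but its framework is due to \cite{OAI}. From there we take the slender vortex, the cone of stresses, the matching of radial moments, the loops in Lemma \ref{loops}, and the pulses separated by a fast variable. Our formulation of these follows \cite{LR1,LR2}. Three things are new. We move energy through the vortex with arbitrarily small loss, which is what a sharp dimension requires. We balance the tension of a vortex whose circulation grows like $r^{-\gamma}$ for any $\gamma<\frac12$. And we handle the nonlocal dissipation, which for $\alpha>1$ even gives control of the flow at the axis. The use of a phase gradient to carry energy was suggested by Mooney's examples for parabolic systems \cite{Mo}.

Section 2 introduces the stress of a slender vortex. Section 3 fixes the Cantor set, and Section 4 explains the argument informally. Sections 5--7 construct an inviscid vortex whose stress lies in the cone. Section 8 adds the dissipation. Section 9 produces the stress by pulses and completes the proof.

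\medskip\noindent{\bf Remark on constants and notation.}
We put the blowup at $t=0$ and work on $t\le0$. We write $A\lesssim B$ for $A\le CB$, and $A\approx B$ for a two-sided bound. Constants may depend on parameters already chosen and on the number of derivatives taken, but never on the point or the scale. Subscripts $y,z,t$ denote derivatives, and superscripts $r,\theta,z$ denote components.

\section{Preliminaries}

We use cylindrical coordinates and $y=r^2/2$. A \emph{profile} is a pair of functions $\Gamma,W$ of $(y,z,t)$. Put $\Omega=\Gamma/r^2$ and
\[
I=\int_0^y\Gamma,\quad M=\int_0^yW,\quad J=\int_0^yW\Gamma,\quad S=\int_0^y(W^2-y\Omega^2),\quad p=-\int_y^\infty\Omega^2 .
\]
The profile describes the divergence-free field $U=(-M_z/r,\ \Gamma/r,\ W)$. For a tangential vector $Z=(Z^\theta,Z^z)$ let $\cD Z=(r^{-2}\partial_r(r^2Z^\theta),\,r^{-1}\partial_r(rZ^z))$. The tangential part of $U_t+U\cdot\nabla U+\nabla p$ is $\cD\Sigma$, where the \emph{stress} $\Sigma$ is given by
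\begin{equation}\label{stress}
r^2\Sigma^\theta=I_t+J_z-M_z\Gamma,\qquad r\Sigma^z=M_t+(S+yp)_z-M_zW .
\end{equation}
If $S(\infty)=0$, then $S+yp=-\int_y^\infty(W^2+p)$.

Our profiles have $\Omega>0$ and $\Omega_y<0$. Define the \emph{shear} and its \emph{index} by
\[
g=(r^2\Omega_y,\ rW_y),\qquad v=\frac{|g|^2}{-\Omega g^\theta}.
\]
If $W_y=0$, then $v=2-2y\Gamma_y/\Gamma$. At a point, the profile is \emph{stable} if $v<2$, and \emph{relaxed} if
\begin{equation}\label{cone}
\Sigma\cdot g>0,\qquad (v-2)(\Sigma\cdot g^\perp)^2<2(\Sigma\cdot g)^2 .
\end{equation}
For fixed $g$ these inequalities define a convex cone. The profile is \emph{admissible} if it is relaxed and $2<v<3$. We call $\Sigma\cdot g=r^2\Sigma^\theta\Omega_y+r\Sigma^zW_y$ the \emph{production}.

A profile is \emph{balanced} if, for each $(z,t)$, the points where it is not relaxed are covered by finitely many disjoint compact intervals in $y>0$ with the following properties. On each interval the profile is stable, it is relaxed at the endpoints, and $\int\Sigma\cdot g\,dy>0$.

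\section{Hausdorff dimension and scales}

Let $\delta>0$ be a small absolute constant, to be fixed in Section 9, and put $\delta'=(\alpha-1)\delta$. Since $d<5-4\alpha$, we can choose $h>0$ so small that
\begin{equation}\label{budget}
\gamma:=2\alpha-2+h(1+\delta')\quad\text{satisfies}\quad 2\gamma<(1-h)(1-d).
\end{equation}
In particular $h<\gamma<\frac12$.

Let $q$ be a large integer. Define $\Lambda$ by $\Lambda^{1-h}=q^{1/d}$, and put $L_n=\Lambda^{-n(1-h)}$. Starting from $[0,1]$, replace each interval of length $L_{n-1}$ by $q$ equally spaced subintervals of length $L_n$. The limit $K$ has Hausdorff dimension $d$. The gaps created at step $n$ have length $\approx L_{n-1}/q$, which is much larger than $\Lambda^\gamma L_n$. Let $D(z)$ be a regularized distance to $K$.

We now attach a core radius to each length $\varrho$. Put
\[
\ell(\varrho)=\Lambda^{-n}\ \text{ on }[\Lambda^\gamma L_{n+1},L_n],\qquad
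\ell(\varrho)=\Lambda^{-n}(\varrho/L_n)^{1/\gamma}\ \text{ on }[L_n,\Lambda^\gamma L_n],
\]
and mollify in $\log\varrho$. Let $T(\varrho)=C_0\varrho\,\ell(\varrho)^{1+\gamma}$ with $C_0$ large, and define $L(t)$ by $T(L(t))=|t|$. Let $\varrho(z,t)$ be a smooth monotone maximum of $D(z)$ and $L(t)$, equal to the larger one when their ratio is outside $[\frac12,2]$. From now on $\ell$ and $T$ are evaluated at $\varrho(z,t)$. Only small values of $\varrho$ matter.

For small $\tau_0>0$ define a clock by $\tilde T=|t|+\tau_0T$ and $\vartheta=-\log\tilde T$. Then
\begin{equation}\label{clock}
1/\tilde T\le\vartheta_t\le2/\tilde T,\qquad |\vartheta_z|\lesssim\tau_0T/(\varrho\tilde T),
\end{equation}
with a constant independent of $q$.

Let $\lambda$ be a smooth maximum of $r$ and $\ell$ of the same kind, and let $\eps=\lambda^h$. The \emph{local units} at a point are $\lambda$ for $x_\perp=(x_1,x_2)$, $\lambda^{1-h}$ for $z$, $\lambda^{2+\gamma-h}$ for $t$, and $\lambda^{-1-\gamma}$ for tangential velocity. For functions of $(z,t)$ alone we take $\lambda=\ell$. Formula \eqref{stress} is invariant under this change of units, and the dissipation acquires the coefficient $\eps^{\delta'}$.

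A function is \emph{regular} if each of its derivatives is bounded in local units, uniformly over all points. These bounds may depend on $q$. A regular function is called small if it and its first derivatives in $(z,t)$ are small in local units. Strict inequalities are always meant uniformly: they also hold for all limits of rescaled profiles. At the axis, smallness and uniformity refer to the smooth functions $\Omega,\Omega_y,W_y,\Sigma^\theta/r^2,\Sigma^z/r$.

\begin{lemma}\label{deficit}
There is a function $Y(z,t)$ with $Y_z\approx\ell^{2-\gamma}$ and $|Y_t|\lesssim C_0^{-1}\ell^{1-2\gamma}$. The same upper bounds hold after applying any powers of $\varrho\partial_z$ and $T\partial_t$. The constants do not depend on $q$ or $C_0$.
\end{lemma}

\begin{proof}
Let $Y_0'(z)=\ell(D(z))^{2-\gamma}$. Let $\sigma=cL(t)\psi(D/L(t))$, where $\psi=1$ on $[0,2]$, $\psi=0$ on $[4,\infty)$, and $c$ is small. With a bump $\varphi$ on $[-1,1]$, put $Y=\int Y_0(z+\sigma a)\varphi(a)\,da$.

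Where $D\ge L(t)$, the integrand is smooth on the scale $\varrho$, and $|\sigma_z|\le\frac12$. Where $D\le2L(t)$, $Y$ is a convolution on a scale $\approx\varrho$, and derivatives can be put on $\varphi$. Also $|\sigma_t|\lesssim\varrho/T$.

It remains to prove the lower bound in the second case. Take $C$ large and $n$ with $CL_{n+1}\le\varrho<CL_n$. The set $\{D\le\min(\varrho/C,\Lambda^\gamma L_{n+1})\}$ consists of short intervals at distance $\gtrsim L_n/q$ from each other. It therefore occupies a small part of the interval of integration. Outside it, $\ell(D)\gtrsim\ell(\varrho)$.
\end{proof}

The next lemma is where the hypothesis on $d$ enters.

\begin{lemma}\label{drain}
Fix $C_0,C_1,\tau_0$. If $q$ is large, there are regular functions $\Xi(z,t)\in[\frac12,1]$ and $Q(z,t)$ such that $\Xi_t\le0$, $|\Xi_z|\le1/\varrho$, and
\[
-\ell^{-2\gamma}\Xi_t-Q_z\ \ge\ C_1\ell^{-2\gamma}/\tilde T .
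\]
\end{lemma}

\begin{proof}
Take a partition of unity $\chi_n(\varrho)$ subordinate to the intervals $[\Lambda^\gamma L_{n+1},2\Lambda^\gamma L_n]$. The function $C_1\chi_n\ell^{-2\gamma}/\tilde T$ splits into pieces $F^c$, one near each interval $c$ of length $L_n$.

A dyadic range $\varrho\approx\varrho_1$ contributes $\lesssim\ell(\varrho_1)^{-2\gamma}(\varrho_1+L_n)\lesssim\Lambda^{2\gamma n}L_n$ to $\iint F^c$, with a constant independent of $q$. So $e^c(t)=\int F^c\,dz$ satisfies $\int e^c\,dt\lesssim\Lambda^{2\gamma n}L_n\log\Lambda$.

Choose bumps $w^c(z)$ of integral one and disjoint supports, each spread over a fixed fraction of the middle of a gap of length $\approx L_{n-1}/q$ adjacent to $c$. There $\ell\approx\Lambda^{-(n-1)}$ whenever $e^c\ne0$. Put
\[
\Xi=1-C\sum_c\Lambda^{-2\gamma(n-1)}w^c(z)\int^te^c,\qquad Q=\sum_c\int^z(e^cw^c-F^c)\,dz' .
\]
These are regular and satisfy the required inequality. Finally, $1-\Xi$ and $\varrho|\Xi_z|$ are $\lesssim\Lambda^{2\gamma-(1-h)(1-d)}\log\Lambda$, which is small by \eqref{budget}.
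\end{proof}

\section{Heuristic}

Picture $q^n$ vortex cores of radius $\Lambda^{-n}$, length $L_n$ and circulation $\Lambda^{\gamma n}$. They outrun the dissipation because $\gamma>2\alpha-2$. Their total energy decreases with $n$ because of \eqref{budget}. The question is whether the fluid can pass from one generation to the next.

Short waves can grow out of a negligible force, exert a stress, and die by dissipation. They can do this wherever the profile is admissible. In the stable part of the vortex, further oscillations move energy from one radius to another for free, so only the integrated production matters there. We therefore keep the exterior close to $\Gamma=y^{-\gamma/2}$ and shrink a stable core inside it.

This costs angular momentum, which we bring along the axis by a slow circulation. It also costs energy. That is released in the gaps of $K$ and carried by a very thin circulation, whose capacity $\Gamma^3/r$ can be made as large as we like.

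One constraint remains: the tension $\int y\Omega^2$ of the vortex must be balanced by axial jets, so that $S(\infty)=0$. Such jets are unstable. They decay, and energy cannot pass through them. We put them at very small radii and rebuild them in turn, passing energy outward between them as through a system of locks.

\section{The vortex and its tension}

We begin with the schedule of the locks. Think of slots numbered inward. Slot $i$ has swirl energy $E_i$, and $\beta_i$ is the ratio of axial to swirl velocity in it.

\begin{lemma}\label{cycle}
Given $k>1$, there are an integer $m$ and smooth periodic functions $E_i>0$ and $\beta_i\in[0,1]$, $1\le i\le m$, with $\sum E_i(2\beta_i^2-1)\ge1$ and the following property. Near each time there is a nonempty set of \emph{active} indices, not containing $1$, such that:
\begin{enumerate}
\item $\beta_i=0$ for inactive $i$;
\item $E_i'<0$ and $|\beta_i'|\le-E_i'/(kE_i)$ for active $i$;
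\item $\sum E_i'<0$ over each maximal run of consecutive inactive indices that does not contain $m$.
\end{enumerate}
\end{lemma}

\begin{proof}
Put $c=e^{-2k}$. To \emph{fire} a slot means to raise $\beta_i$ from $0$ to $1$ while $E_i$ falls by the factor $c$. To \emph{empty} it means to let $E_i$ fall to a very small level, and then to return $\beta_i$ to $0$ while $E_i$ falls further. Both operations can be done in accordance with (2).

Take an integer $N\ge100/c^2$ and let $m=2N+3$. Start with $E_1=1$, $E_2=10$, $\beta_2=1$, and all other slots empty. Do the following in order.
\begin{enumerate}
\item[(a)] For $i=3,\dots,N+2$ in turn, raise $E_i$ to $1$ and fire.
\item[(b)] Raise $E_{N+3}$ to $Nc/2$.
\item[(c)] Repeat (a) for $i=N+4,\dots,m$.
\item[(d)] Empty slots $2,\dots,N+2$.
\item[(e)] Raise $E_1$ to $1$ and $E_2$ to $10/c$, while $E_{N+3}$ falls to a very small level. Then fire slot $2$.
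\item[(f)] Empty slots $N+4,\dots,m$, and restore the initial values of $E_3,\dots,E_m$.
\end{enumerate}
Meanwhile every $E_i$ not mentioned decreases very slowly. The targets in (e) are adjusted slightly so that the cycle closes.

An energy increases only in the run containing $m$, or in (e). In (e) the total of the run can be made to decrease, since $Nc/2\ge50/c$. Up to small errors, $\sum E_i(2\beta_i^2-1)$ starts at $9$, stays above $8$, and equals $Nc/2-1$ after (d). All the conditions survive smoothing of the corners.
\end{proof}

Put $B=y^{1-\gamma/2}\exp(t\,y^{-(2+\gamma-h)/2})$. A profile has the \emph{standard exterior} beyond $y_0$ if $S(\infty)=0$ and, for $y\ge y_0$,
\begin{equation}\label{ext}
M=0,\qquad I=\frac{y^{1-\gamma/2}}{1-\gamma/2}-\eta B-Y_z,\qquad J=Y_t .
\end{equation}
Then $\Sigma^\theta=-\eta B_t/r^2<0$, $\Sigma^z=0$ and $v=2+\gamma+O(\eta)$. So for small $\eta>0$ this exterior is admissible.

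\begin{proposition}\label{vortex}
For suitable $C_0$ and $q$ there are a regular function $b\approx\ell^2$ and a profile with the following properties. It has $v<3$ and the standard exterior beyond $2b$. It is regular on $y\ge cb$ for every $c>0$. For small $y/b$ it has $W=0$ and $\Gamma=\mathrm{const}\cdot b^{-\gamma/2}(y/b)^{1/8}$. It is balanced, except that its innermost interval is $[0,y'']$ and there, in place of positivity,
\begin{equation}\label{inner}
\int_0^{y''}\Sigma\cdot g\,dy>Q_z
\end{equation}
for a regular function $Q(z,t)$.
\end{proposition}

\begin{proof}
We choose the parameters in the order $C_0$, the cycle, $s_0$, $\omega$, $\tau_0$, $q$, $\eta$, $\eta_1$. Until $q$ is chosen, constants do not depend on it.

\emph{The core.} Let $G(X)=\min(X^{1/8},X^{-\gamma/2})$, with $\log G$ mollified in $\log X$ on a small scale $\eta_1$. The number $d_0=\int_0^\infty(X^{-\gamma/2}-G)\,dX$ is close to $(1-\frac\gamma2)^{-1}-\frac89>0$. Define $b$ by $d_0b^{1-\gamma/2}=Y_z$, and put $\Gamma_b=b^{-\gamma/2}$ and $s=\log(y/b)$. Start from $\Gamma=\Gamma_bG(y/b)$ and $W=0$. For $s\le-1$ this gives $I=\Gamma_b\,y\,a(s)$ with $a=\frac89e^{s/8}$.

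\emph{The slots.} We change $a$ on $s<-s_0$. We keep $0<a'/a\le\frac18$ and $|(\log(a'/a))'|\le\frac12$, which preserves stability. Going inward, lay out $m+1$ slots, separated and bordered by ramps of a fixed large length. On the ramps, and beyond the last one, $a'/a=\frac18$. On a slot of length $R_i$ we have $a'/a\le R_i^{-2}$, except on two end pieces of length $O(\log R_i)$. The length is chosen so that $\int a^2\,ds=4$ over the slot.

As $s_0\to\infty$ we have $a\to0$ and $R_i\to\infty$, and $o(1)$ below refers to this limit. Let $\chi_i$ equal $1$ on slot $i$ and fall to $0$ across the adjacent ramps. Let $\tilde\chi_i$ be a cutoff to the flat part of the slot, rising over a length $R_i^{1/2}$.

\emph{The profile.} Evaluate the functions of Lemma \ref{cycle} at $\omega\vartheta$, and let $\Xi$ be as in Lemma \ref{drain}. On $s\le-s_0$ put
\[
I=\Gamma_b\,y\,a\,E_*^{\chi_{m+1}/2}\prod_{i\le m}(\Xi E_i)^{\chi_i/2},\qquad
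M=\frac{2I}r\sum_{i\le m}\beta_i\tilde\chi_i .
\]
Add to $M$ the circulation $A\Gamma_b\sqrt b\,\psi(y/b)$, where $\psi$ is a bump in $(\frac14,\frac12)$. Subtract $\eta B\chi(y/b)$ from $I$, where $\chi$ rises from $0$ to $1$ on $[\frac12,\frac34]$.

Choose $A(z,t)$ so that $J=Y_t$ for $y\ge b$. By Lemma \ref{deficit}, $A=O(1/C_0)+o(1)$, so the circulation preserves stability when $C_0$ is large. Next,
\[
\Gamma_b^{-2}S(\infty)=\Xi\sum E_i(2\beta_i^2-1)-E_*-S_0+o(1).
\]
Here $S_0$ comes from $s\ge-s_0$, and it is bounded independently of the cycle. Multiply all $E_i$ by a constant so that the first term exceeds $S_0+2$, and solve $S(\infty)=0$ for $E_*(z,t)$. Then $E_*$ and all $\Xi E_i$ lie in a fixed compact subset of $(0,\infty)$. So the ramps remain stable if they are long enough. We now have \eqref{ext}.

\emph{The active slots.} On $s\le-s_0$, the main terms in \eqref{stress} are those in which $\partial_t$ falls on $\omega\vartheta$ or on $\Xi$. By \eqref{clock}, the other terms are of relative size $O(1/\omega+\tau_0)$. The constant here depends on $s_0$, so we take $\omega$ large and then $\tau_0$ small.

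In the flat part of an active slot put $\beta=\beta_i\tilde\chi_i$. Up to small relative errors,
\[
g=-\Omega\,(2,\beta),\qquad v=2+\beta^2/2,\qquad \Sigma\ \text{is a positive multiple of}\ -(\tfrac12,\ \beta+O(1/k)).
\]
The second inequality in \eqref{cone} becomes $\frac98\beta^4<2(1+\beta^2)^2$, up to $O(1/k)$. So for a fixed large $k$ the profile is relaxed there. On the end pieces of an active slot, $W=0$, $v<2$ and $\Sigma^\theta<0$, so it is relaxed there as well.

\emph{The outer edge.} Near $y=b$ we compute the stress from infinity. This gives $\Sigma=(-\eta B_t/r^2,0)+O(\eta_1)$ on $y\ge(1-3\eta_1)b$. So the profile is relaxed there if $\eta_1\ll\eta$.

\emph{The intervals.} We take the components of $[0,(1-2\eta_1)b]$ that remain after removing the active slots, slightly enlarged. The profile is stable on them. A component consisting of a single ramp between active slots has $I_t<0$, hence positive production.

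An inactive slot contributes $\int I_t\Omega_y\,dy=-\Gamma_b^2\,\partial_t(\Xi E_i)$ to the production. The error, including the adjacent ramps, is $o(1)\Gamma_b^2(\omega\vartheta_t+|\Xi_t|)$. The region $s\ge-s_0$ contributes an error of the same size, through $A_t$, together with $O(\Gamma_b^2(1+\omega\tau_0)/\tilde T)$. Hence property (3) and $\Xi_t\le0$ make the production positive on every interval except the innermost.

The innermost interval contains slot $m+1$. Since $\partial E_*/\partial\Xi\ge1$, its production is at least
\[
c\,\ell^{-2\gamma}\Big(-\Xi_t-\frac{C_1}{2\tilde T}\Big),
\]
with $c,C_1$ independent of $q$. Choose $q$ by Lemma \ref{drain} to obtain \eqref{inner}. Finally take $\eta$ so small that it affects none of the inequalities inside.
\end{proof}

\section{Energy transport and the axis}

Our remaining modifications disturb the radial moments slightly. We repair them as follows.

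\begin{lemma}\label{repair}
Suppose a profile is sufficiently close to \eqref{ext} on $2b<y<3b$. Then any sufficiently small regular changes in $I,M,J,S$ can be produced by a small regular change of $\Gamma,W$ supported in that interval.
\end{lemma}

\begin{proof}
At $W=0$ the derivative of the four integrals is
\[
(\dot\Gamma,\dot W)\mapsto\Big(\int\dot\Gamma,\ \int\dot W,\ \int\Gamma\dot W,\ -\int\Omega\dot\Gamma\Big).
\]
Neither $\Gamma$ nor $\Omega$ is constant, so this map is invertible on the span of four fixed bumps in $y/b$. Apply the implicit function theorem at each $(z,t)$.
\end{proof}

The repair changes $p$ and \eqref{stress} by small amounts. It therefore preserves strict inequalities already established.

\begin{proposition}\label{axis}
There is a regular balanced profile with $v<3$ and the standard exterior beyond $3b$, which is smooth at the axis and admissible near it.
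\end{proposition}

\begin{proof}
We modify the profile of Proposition \ref{vortex} at four successively smaller radii, and apply Lemma \ref{repair} each time. We use local units.

\emph{Carrying the energy.} Add to $M$ a function $\psi=c(z,t)X^{3/4}\psi_0(y/(Xb))$, where $\psi_0$ is a fixed bump and $X$ is small. Choose the bounded regular function $c$ so that $-\int\psi\,\Omega\Gamma_y\,dy=Q$. This is possible because $\Gamma\approx y^{1/8}$ there.

The new axial velocity is $O(X^{-1/4})$, while the swirl velocity is $\approx X^{-3/8}$. So the profile remains stable. The changes in $J$ and $S$ are $O(X^{1/2})$. Put $H=p+y\Omega^2$, so that $H_y=\Omega\Gamma_y$. Integrating \eqref{stress} by parts, the production of $[0,y'']$ changes by
\[
\int(\psi_zH_y-\psi_yH_z)\,dy-\tfrac12\partial_t\!\int\psi_y^2\,dy-\tfrac12\partial_z\!\int\psi_y^3\,dy+o(1)=-Q_z+o(1).
\]
By \eqref{inner} it is now positive.

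\emph{Constant swirl speed.} On $y<2X_1b$, with $X_1\ll X$, raise the slope $y\Gamma_y/\Gamma$ from $\frac18$ to $\frac12$. The swirl speed near the axis is then a regular function $u_1(z,t)>0$. The production and the moments change by $O(X_1^{1/4})$.

\emph{The flow on the axis.} Put $U_0=\ell^{-1-\gamma}$, $\varphi=\int^tU_0^2\,dt'$ and $V=\int^tU_0/T\,dt'$, integrating from a fixed time. Successive generations contribute geometrically increasing amounts, so $\varphi$ and $V$ are regular. For a large constant $A$ put
\[
W_0=A\varphi_z-V,\qquad p_0=-A\varphi_t-\tfrac12W_0^2 .
\]
Then
\begin{equation}\label{drag}
\partial_tW_0+W_0\partial_zW_0+\partial_zp_0=-U_0/T<0 .
\end{equation}

Let $N(z,t)$ be large. Let $\chi$ be a function of $N^{-1}\log(\ell/r)$ that rises from $0$ to $1$ on $[\frac13,\frac23]$. Near the axis set
\[
\Omega=u_1(r^2+\chi\,\ell^2e^{-2N})^{-1/2},\qquad W=\chi W_0 .
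\]
The pressure at the axis is $-u_1^2(N+O(1))$, and its derivative in $N$ is close to $-u_1^2$. Choose $N$ so that it equals $p_0$. Then $N\gtrsim A+W_0^2$.

Where $\chi$ varies, $v=1+O(W_0^2/N^2)+o(1)$. Further in, $0<v<1$. All changes occur in $r\le\ell e^{-N/3}$, and $N$, $W_0$ and their derivatives grow polynomially in $A$. So the changes in the production and the moments tend to zero as $A\to\infty$. The profile is now smooth at the axis.

\emph{A small jet.} Let $\chi_1(r/\ell)$ fall from $1$ to $0$ on $[r_1,2r_1]$, with $r_1$ very small. Change $W$ on $r\le2r_1\ell$ by setting $W_y=-\chi_1(-\frac52\Omega\Omega_y)^{1/2}$. There $v=\frac52\chi_1^2+O(r^2)$. By \eqref{drag},
\[
\Sigma^z=-\tfrac r2\,(U_0/T+o(1)),\qquad \Sigma^\theta=O(r^2).
\]
Where $\chi_1\ge\frac12$, the angle between $\Sigma$ and $g$ is thus $O(r)$, and the profile is relaxed. Where $\chi_1\le\frac34$ it is stable. Start the innermost interval between these two places. Its production changes by $o(1)$ as $r_1\to0$.
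\end{proof}

\section{Two oscillations}

The first oscillation is fast in time. It carries energy across the stable intervals.

\begin{lemma}\label{shake}
The profile in Proposition \ref{axis} may be taken relaxed everywhere.
\end{lemma}

\begin{proof}
Because the profile is balanced, for each $(z,t)$ there is a function $\Phi(y)$, supported inside the stable intervals, with $\Sigma\cdot g+\Phi_y>0$ for all $y>0$. This condition is open and convex. A partition of unity in $(z,t)$ therefore gives a regular $\Phi$, supported in the stable set and in $c\le y/b\le1$. Write $\Phi=|g|^2(A_+^2-6A_-^2)$ with $A_\pm$ regular and supported in that set. For example, take $A_-=C\chi$ and $A_+=\chi(6C^2+\Phi/|g|^2)^{1/2}$, where $\chi=1$ on the support of $\Phi$.

Given a tangential field $Z$, add $r^2Z^\theta$ to $I$ and $rZ^z$ to $M$. Then $g$ changes by
\[
\mathcal LZ=\partial_y(r^2Z_y)-r^{-2}(4Z^\theta,Z^z),
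\]
and $\Sigma$ changes by $Z_t$ plus terms with no time derivative.

Take a new large $\omega$, and a new clock with $\tau_0=\omega^{-2}$. Put $m=\omega^{1/10}$ and $\omega'=\omega\vartheta_t$. In local units, $\omega\lesssim\omega'\lesssim\omega^3$ and $\omega|\vartheta_z|\lesssim\omega^{-2}\omega'$. Let
\[
\phi_+=\omega\vartheta+m\log y,\qquad \phi_-=3\omega\vartheta-2m\log y,
\]
\[
Z^1=(\omega'm)^{-1/2}(A_+\cos\phi_++A_-\cos\phi_-)\,g^\perp .
\]
Since $Z^1\perp g$, we have $Z^1_t\cdot g=O(|Z^1|)$.

Let $\partial'$ be the part of $\partial_t$ that falls on the phases. The average of $\partial'Z^1\cdot\mathcal LZ^1$ over $\omega\vartheta$ equals $\partial_y$ of the average of $r^2\,\partial'Z^1\cdot Z^1_y$. The latter average is $|g|^2(A_+^2-6A_-^2)=\Phi$. Hence
\[
\partial'Z^1\cdot\mathcal LZ^1=\Phi_y+F,
\]
where $F=O(m)$ involves only the phases $2\phi_\pm$ and $\phi_+\pm\phi_-$. Each of these oscillates both in $t$ and in $y$. Put $Z^2=-(\partial')^{-1}F\,g/|g|^2$, which is $O(m/\omega')$, and let $Z=Z^1+Z^2$.

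The shear changes by $o(1)$, so the support of $Z$ remains stable. The new production is
\[
\Sigma\cdot g+\Phi_y+O(m^{5/2}\omega^{-1/2})>0 .
\]
Indeed, the largest errors are $Z^1_t\cdot\mathcal LZ^2$ and $Z^2_t\cdot\mathcal LZ^1$, and the $z$-derivatives of the phases contribute $O(m^{1/2}\omega^{-1/2})$. At a stable point, positive production is all that \eqref{cone} requires.

Finally we check that the changes in $J$, $S$ and $p$ are small, including their time derivatives. Terms that oscillate in $y$ integrate to $O(m^{-N})$ for every $N$. Terms that oscillate neither in $y$ nor in $t$ are $O(m/\omega')$, with time derivative $O(m/\omega)$. The remaining terms contain $Z^2$ and a second factor, and their time derivatives are $O(m^{5/2}\omega^{-1/2})$. Lemma \ref{repair} completes the proof.
\end{proof}

The second oscillation is fast in $r$. It makes the shear unstable without changing the stress much. The construction is that of \cite{OAI}.

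\begin{lemma}\label{loops}
The profile in Proposition \ref{axis} may be taken admissible everywhere.
\end{lemma}

\begin{proof}
We work on the range $c\le y/b\le2$, outside which the profile is already admissible. Write $g=-\Omega a_0(1,s_0)$, so that $v=a_0(1+s_0^2)$. The function $P(s)=-\Sigma\cdot(1,s)$ is affine with slope $\pi_1=-\Sigma^z$, and $P(s_0)>0$. For $\mu\ge0$ define
\[
s(\phi)=s_0+\frac{P(s_0)}{2\pi_1}\Big(\frac{e^{\mu\pi_1\sin\phi}}{\langle e^{\mu\pi_1\sin\phi}\rangle}-1\Big),
\]
where the brackets denote the mean in $\phi$. This extends smoothly to $\pi_1=0$. It has mean $s_0$, and $P(s)\ge P(s_0)/2$. Its standard deviation is a smooth function of $\mu$ with positive derivative, and it increases from $0$ to $\infty$.

For a small $\eta_2$, choose a cutoff $\chi(v)$ equal to $1$ for $v\le2+\eta_2/4$ and to $0$ for $v\ge2+\eta_2/2$. Choose $\mu$ so that
\[
v_*:=a_0\langle1+s^2\rangle=v+\chi^2\,(2+\eta_2-v).
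\]
Then $\mu$ is regular, and it is bounded independently of $\eta_2$.

Put $a=v_*/(1+s^2)$, and parametrize the loop by the probability measure $(a_0/a)\,d\phi/2\pi$. The loop $-\Omega a(1,s)$ then has mean $g$ and constant index $v_*$. Where $\chi\ne0$ we have $2+\eta_2/4\le v_*\le2+\eta_2$, so the whole loop satisfies \eqref{cone} if $\eta_2$ is small. Where $\chi=0$ the loop is constant.

Take the mean-zero primitive of the loop minus $g$, and evaluate it at the phase $N\log r$. Add $1/N$ times its first component to $\Omega$, and $r/N$ times its second component to $W$. The new shear follows the loop up to $O(1/N)$. The phase does not depend on $(z,t)$, so the moments and the stress change by $O(1/N)$. Take $N$ large and apply Lemma \ref{repair}.
\end{proof}

\section{Dissipation}

The operator $(-\Delta)^\alpha$ could transmit the fast motion of small cores to distant regions. We prevent this by removing the low transverse frequencies of each scale. First we remove the terms $Y_z$ and $Y_t$ from \eqref{ext}.

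\begin{lemma}\label{far}
There is a regular admissible profile for which $I$ and $M$ are regular, $J(\infty)=S(\infty)=0$, and $M=\Sigma^z=0$ for $r\ge C\ell$.
\end{lemma}

\begin{proof}
Use the units $\ell=1$, and let $R$ be large. Add $Y_z$, multiplied by a step that rises on $R\le r\le2R$, to $I$. Add to $M$ a bump on the same range, of size $O(R^\gamma)$, chosen so that $J(\infty)=0$. The relative change in the shear is $O(R^{2\gamma-1})$. The stress changes by $O(R^{\gamma-1})$ on this range. Further in, computed from infinity, $\Sigma^z$ changes by $O(R^{2\gamma-2}/r)$.

To dominate these terms, subtract from $I$ the sum
\[
R^{-1/2}\sum_n\Lambda^{\gamma n}\,y\,\chi(\Lambda^nr)\,\psi_n(z)\,\zeta(\Lambda^{n(2+\gamma-h)}t),
\]
written in the original variables. Here $\chi$ is a cutoff to $[C',C'R]$, and $\psi_n$ is a cutoff to the $CL_n$-neighborhood of $K$. The function $\zeta$ is nondecreasing, vanishes for large negative arguments, and has $\zeta'>0$ on $[-C,0]$. We take $C$ and then $C'$ large.

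This changes the shear by the relative amount $O(R^{\gamma-1/2})$. Its contribution to $\Sigma^\theta$ is nowhere positive. Near a given $(z,t)$, only a bounded number of its terms depend on $z$. Beyond a fixed radius, its contribution to $\Sigma^\theta$ is $\lesssim-R^{-1/2}$ wherever anything depending on $z$ has been changed. Its contribution to $\Sigma^z$ is $O(R^{-1/2}r^{-1-\gamma})$ on that range, and zero further out.

Since $\gamma<\frac12$, the negative $\Sigma^\theta$ dominates all these errors for $r\ge r_0$, with $r_0$ independent of $R$. For $r\le r_0$ all changes are $O(R^{-1/2})$. So is the change in $S(\infty)$, which we remove by Lemma \ref{repair}.
\end{proof}

We next choose the full tensor that the pulses will supply. Put $\mathbf n=g/|g|$, $\mathbf k=\mathbf n^\perp$, $c_v=((v-2)/2)^{1/2}$, and
\[
\mathbf b(x)=e_r-x\mathbf k-c_v(1+x^2)^{1/2}\mathbf n .
\]
Let $x_i$ run over $\pm1,\pm2,\pm x_*$, with $x_*$ large. Put
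\begin{equation}\label{tensor}
\cR_0=\sum_i\alpha_i\,\mathbf b(x_i)\otimes\mathbf b(x_i).
\end{equation}
Four of the weights are a small fixed multiple of $|\Sigma|$. The two belonging to $\pm x_*$ are determined by $(\cR_0^{r\theta},\cR_0^{rz})=-\Sigma$. By \eqref{cone}, all $\alpha_i\approx|\Sigma|$. By symmetry, $\cR_0^{\theta z}=0$ for $r\ge C\ell$.

The functions $1$, $x$, $x^2$, $(1+x^2)^{1/2}$ and $x(1+x^2)^{1/2}$ are independent on our six points. So the six matrices in \eqref{tensor} span the hyperplane $\cR^{\mathbf{nn}}=c_v^2(\cR^{rr}+\cR^{\mathbf{kk}})$. This hyperplane does not contain the identity, because $v<3$. Therefore:
\begin{equation}\label{span}
\text{\emph{the six matrices and the identity span all symmetric matrices, uniformly.}}
\end{equation}

Call a function on $\R^3\times[-1,0]$ \emph{negligible} if it lies in $H^k$ for every $k$. This includes everything that comes from finitely many generations. It also includes any sum over generations $n$ of terms that are $O(\Lambda^{-nN})$ in every $H^k$ for every $N$.

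Let $\chi_n(\lambda)$ be a partition of unity with $\lambda\approx\Lambda^{-n}$ on its supports. Let $U_n$ be the field with primitives $\chi_nI$ and $\chi_nM$. Let $\Pi_n$ be a smooth radial Fourier cutoff in $x_\perp$ to frequencies $\lesssim\Lambda^n/R$. The \emph{filtered} field is $\sum_{n\ge n_1}(1-\Pi_n)U_n$. It is axisymmetric and divergence free, and it vanishes for $t\le-\frac12$ if $n_1$ is large.

\begin{lemma}\label{filter}
Let $R$ be large. After a small repair, the filtered field has $J(\infty)=S(\infty)=0$ for small $\varrho$. For small $\lambda$ its profile is regular, and its shear and stress are as close as we wish to those of Lemma \ref{far}. Up to a negligible error, its dissipative term is regular and of size $\eps^{\delta'}$ in local units, and so is the $\cD$-primitive of that term.
\end{lemma}

\begin{proof}
Use the units of generation $n$. The primitives of $U_n$ have compact support. So its axial component has no moments of order $\le1$ in $x_\perp$, and its swirl has none of order $\le2$. Hence the tangential part of $\Pi_nU_n$ is $O(R^{-4})$. It decays rapidly in $r/R$, and it gains $1/R$ with each derivative in $x_\perp$.

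Consider a point with $\lambda=s\Lambda^{-n}$ and $s\ge1$. Passing to its local units multiplies velocities by $s^{1+\gamma}$, and a derivative in $z$ or $t$ by at most $s^{2+\gamma}$. The change in the velocity and its first derivatives is thus
\[
O\big(R^{-4}s^{3+2\gamma}(1+s/R)^{-N}\big).
\]
For $s\le1$ it is $O(R^{-4}s^{1+\gamma})$. The sum over $n$ is $O(R^{2\gamma-1})$, which is small. Rapid decay in $s/R$ also gives regularity.

The integrals in \eqref{stress}, taken from infinity, change by no more than this. For $J$ we use that only generations with $\Lambda^{-n}\approx\ell$ have an axial component. Omitting the terms $n<n_1$ changes $p$ and $S(\infty)$ by smooth functions, which are $o(1)$ in local units as $\lambda\to0$. We restore $J(\infty)=S(\infty)=0$ as in Lemma \ref{repair}, with filtered bumps that leave $I$ and $M$ unchanged at infinity.

In the units of generation $n$, the dissipation has symbol $\eps^{\delta'}(|\xi_\perp|^2+\eps^2\xi_3^2)^\alpha$. On the spectrum of $(1-\Pi_n)U_n$ we have $|\xi_\perp|\gtrsim1/R$, so we can expand in $\eps^2\xi_3^2$. Each term is local in $(z,t)$, is a Schwartz function of $x_\perp$, and has no moments. An asymptotic sum of these terms has the same properties, and the remainder is negligible.
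\end{proof}

We will twice sum a sequence of corrections whose orders in $\eps$ tend to infinity, while each derivative costs a fixed power of $1/\lambda$. We do this in the usual way. The $i$th correction, or its vector potential, is cut off to scales below $\lambda_i$, with $\lambda_i\to0$ sufficiently fast. The sum then differs from each partial sum by a smooth function, plus terms whose order of vanishing tends to infinity with the index. An error that is of arbitrarily high order for the partial sums therefore becomes negligible.

Put $\rho=\ell^{h\delta}$. Let $\chi$ be a smooth function of $s=r/(\rho\ell)$ that rises from $0$ to $1$ on $[1,2]$, is positive for $s>1$, and equals $e^{-1/(s-1)}$ for $s$ slightly above $1$.

\begin{proposition}\label{mean}
There are an axisymmetric divergence-free field $U$, a pressure $P$ and a symmetric axisymmetric tensor $\cR$ such that
\[
U_t+\dv(U\otimes U+\cR)+\nabla P+(-\Delta)^\alpha U\quad\text{is negligible.}
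\]
In local units, $\Omega,W,\Omega_y,W_y$ differ from those of Lemma \ref{filter} by $O(\eps^{\delta'})$. The tensor is $\cR=\chi\tilde\cR$, with $|\tilde\cR-\cR_0|\ll|\Sigma|$, plus a term of relative size $\eps$ containing one derivative of $\chi$. The bounds for derivatives lose at most $\eps^{-\delta}$ per derivative, with one extra such factor for $\tilde\cR$.
\end{proposition}

\begin{proof}
Let $\cR^\sharp$ be $\chi\cR_0$ with its $r\theta$ and $rz$ entries removed, cut off to small $\lambda$. Given $U$, define $P$ by integrating the radial equation from infinity, with $\cR^\sharp$ in place of $\cR$. Write the tangential residual as $\cD\Sigma[U]$, integrating from the axis.

We cancel this residual by adding to $\cR^\sharp$ the tensor with entries
\[
(\cR^{r\theta},\cR^{rz})=-\Sigma[U],\qquad \cR^{\theta\theta}=-r\partial_z\Sigma[U]^z .
\]
The last entry leaves the radial equation unchanged, as in \cite{LR2}, and it is of relative size $\eps$. We need two conditions to hold, up to negligible errors.

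First, the primitive should also be computable from infinity. All filtered pieces have no moments, so by the conservation form of the equations it suffices that
\begin{equation}\label{A}
\int_0^\infty(W\Gamma+r\cR^{\sharp\theta z})\,dy=0,\qquad \int_0^\infty(W^2+P+\cR^{\sharp zz})\,dy=0 .
\end{equation}
Second, we need $\Sigma[U]=\chi\mathbf s$ on $r\le2\rho\ell$, with $\mathbf s$ close to the inviscid stress $\Sigma$. We write this as
\begin{equation}\label{B}
\mathbf s=\Sigma[U]+(1-\chi)\mathbf s .
\end{equation}

The unknowns are $\mathbf s$ and the coefficients $c(z,t)$ of the two repairing bumps. Say that $\mathbf s$ has order $\mu$ if $\mathbf s^\theta/r^2$ and $\mathbf s^z/r$ are smooth and $O(\eps^\mu)$, with a loss of $\rho^{-1}$ for each derivative in $x_\perp$ and none for derivatives in $(z,t)$. Let $U$ be the field of Lemma \ref{filter}, plus the bumps, plus the divergence-free field $\mathcal K\mathbf s$ whose tangential part is
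\[
-\sum_n\chi_n(\ell)\,(1-\Pi_n)\,(-\Delta_\perp)^{-\alpha}\,\cD\big((1-\chi)\mathbf s\big).
\]

Suppose $\mathbf s$ has order $0$. In local units, the axial part of $\cD((1-\chi)\mathbf s)$ has transverse Fourier transform $O(\rho^2\langle\rho\xi\rangle^{-N})$. For the swirl part the bound is $O(\rho^3\langle\rho\xi\rangle^{-N})$. Multiply by $\eps^{-\delta'}|\xi|^{-2\alpha}$ and integrate over $|\xi|\gtrsim1$. We find that two derivatives of the axial part of $\mathcal K\mathbf s$, and three of its swirl part, are
\[
O(\eps^{-\delta'}\rho^{2\alpha-2})=O(\eps^{\delta'}).
\]
This is where we use $\alpha>1$. Thus $\mathcal K\mathbf s$ changes $\Omega,W,\Omega_y,W_y$ by $O(\eps^{\delta'})$, and each further derivative in $x_\perp$ costs $\rho^{-1}$. For $r\ge\ell$ it is regular and decays rapidly in $r/\ell$.

The dissipative term of $\mathcal K\mathbf s$ is $-\cD((1-\chi)\mathbf s)$, up to two errors. One is $O(\rho^2)$ and comes from $\Pi_n$. The other is $O(\eps^2\rho^{-C})$ and comes from $\partial_z^2$. So the term $(1-\chi)\mathbf s$ in \eqref{B} cancels. Consequently, a change of order $\mu$ in $\mathbf s$ changes the right side of \eqref{B}, and the integrals in \eqref{A}, by order $\mu+\delta'$. A change of order $\mu$ in $c$ changes those integrals by an invertible linear map, up to order $\mu+\delta'$.

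For $\mathbf s=\Sigma$ and $c=0$, both equations hold up to order $\delta'$. Indeed, the terms omitted from \eqref{stress} are the dissipation, the effect of $\cR^\sharp$, which is $O(\eps\rho^{-C})$, and the radial acceleration, which is $O(\eps^2)$. Contributions from larger radii sum geometrically, because $h<2\gamma$ and $\cR^{\sharp\theta z}$ vanishes there.

Now correct $c$ and then $\mathbf s$, repeatedly. Each round gains $\delta'$. Summing as above, we solve \eqref{A} and \eqref{B} up to $O(\eps^N)$ for all $N$. Use $\chi\mathbf s$ near the axis, the primitive from the axis for $r\lesssim\ell$, and the primitive from infinity beyond. Joining these by cutoffs causes a negligible error. On $r\ge2\rho\ell$ the result is $\Sigma+O(\eps^{\delta'})|\Sigma|$.
\end{proof}

\section{Pulses}

It remains to produce $\cR$. By \eqref{span} we can produce all of it, so the mean flow needs no further adjustment.

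\begin{proposition}\label{pulses}
There is a divergence-free field $\tilde w$, of size $O(\eps^{1/3})$ in local units, such that $u=U+\tilde w$ solves \eqref{NS}, for some pressure, with a negligible force. It is a locally finite sum of compactly supported smooth fields, and for $t\le t_0<0$ only finitely many of them occur.
\end{proposition}

\begin{proof}
At generation $n$ we now use isotropic units: length $\Lambda^{-n}$ and velocity $\Lambda^{n(1+\gamma)}$. The dissipation has coefficient $\nu=\eps^{1+\delta'}$. Derivatives of $U$ in $z$ or $t$ gain a factor $\eps$, and $U^r$ and $\cR$ are $O(\eps)$. On the support of $\chi$ we have $r,\ |g|,\ |\Sigma|/\eps\gtrsim\eps^\delta$.

Put $\kappa=1/20$. We write $\eps^{\mu-}$ for $\eps^{\mu-C\delta}$, with $C$ an absolute constant. We fix $\delta$ so small that these losses total less than $\kappa/8$ in each round of the iteration below.

\emph{Boxes and slots.} Outside the set $\{\chi\ge\exp(-\log^2\eps)\}$ the tensor $\cR$ is negligible. Cover this set, for small $\lambda$, by boxes with bounded overlap. Their sides are $\eps^\kappa$ in $r$ and $\eps^{\kappa-1}$ in $z$ and $t$. Choose cutoffs $\eta_\square$ with $\sum\eta_\square^2=1$ on the set. On a box, the relative variations of $\chi,\Omega,g,\cR$ are $O(\eps^{\kappa-})$. A \emph{label} is a box together with one of the six numbers $x_i$.

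In the original variables put $\sigma=t+r^{2+\gamma-2\kappa h}$. In our units, $\sigma_r$ is $\eps^{-2\kappa}$ times a fixed power of $r$. We treat $\sigma$ as an extra periodic variable and substitute its value at the end. The period at generation $n$ is a power of $2$ in the original variables, and it is $\approx\eps^{-10\delta}$ in our units.

Color the labels with finitely many colors, so that labels whose boxes meet have different colors. The periods of such labels have ratio $2^e$ with $|e|$ bounded. Choose points $c_a\in\R/\mathbb Z$, one for each color, with $c_a\ne2^ec_{a'}$ for $a\ne a'$ and all these $e\ge0$. A label of color $a$ uses only the \emph{slot} $|\tau|<L$. Here $\tau$ is the signed distance from $\sigma$ to the nearest point of $(c_a+\mathbb Z)$ times the period, and $L$ is a small fixed fraction of the period. Distinct labels then have disjoint supports.

\emph{The amplitude equation.} Fix a label, and freeze $\Omega$ and $g$ at the center of its box. Rotate $\mathbf k,\mathbf n$ slightly to $\mathbf k',\mathbf n'$, so that $\mathbf k'\cdot g=-x_i/(2L)$. Put
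\[
x(\tau)=x_i\Big(1+\frac\tau{2L}\Big),\quad \zeta=xe_r+\mathbf k',\quad B=-2\Omega\,\mathbf n'\cdot e_\theta,\quad H=g\cdot\mathbf n'-B .
\]
Then $B\approx H\approx|g|$ and $H/B=c_v^2+o(1)$. Let
\[
G_+=\Big(\frac{BH}{1+x^2}\Big)^{1/2},\qquad G_-=\nu(k|\zeta|)^{2\alpha},
\]
and choose $k$ so that $G_+(0)=G_-(0)$. Then $\eps^{-0.39}\le k\le\eps^{-0.51}$.

For an integer $j\ne0$ and an amplitude $\mathbf a(\tau)\perp\zeta(\tau)$, consider
\begin{equation}\label{ode}
\mathbf a'-2\Omega a^\theta e_r+a^r(2\Omega e_\theta+g)+|j|^{2\alpha}G_-\mathbf a=\mathbf f\pmod\zeta .
\end{equation}
Write $\mathbf a=a_1(e_r-x\mathbf k')-(H/B)^{1/2}(1+x^2)^{1/2}a_2\mathbf n'$. Projecting on $e_r-x\mathbf k'$ and on $\mathbf n'$, the homogeneous equation becomes
\[
a_1'=G_+a_2-(|j|^{2\alpha}G_-+2e)a_1,\qquad a_2'=G_+a_1-(|j|^{2\alpha}G_-+e)a_2,
\]
where $e=xx'/(1+x^2)\in[0,1/L]$.

Put $\mathcal P=\exp\int_0^\tau(G_+-G_-)$. The integrand vanishes at $0$ and has derivative $\approx-|g|/L$. So $\log\mathcal P\approx-|g|\tau^2/L$, and $\mathcal P$ is smaller than every power of $\eps$ for $|\tau|\ge L/2$. The forward propagator of \eqref{ode} is $O(\mathcal P(\tau)/\mathcal P(\tau'))$. Hence a source $O(\mathcal P)$ has a solution $O(L\mathcal P)$ that vanishes at $\tau=-L$.

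For $j=1$, let $\mathbf a_0$ be the homogeneous solution with $a_1=a_2=\mathcal P$ at $\tau=-L$. Both components stay positive, and $a_1+a_2\approx\mathcal P$. The ratio $(a_1-a_2)/(a_1+a_2)$ is damped at the rate $2G_+$ and forced by $O(1/L)$, so it is $O(1/(|g|L))$. Therefore the mean of $\mathbf a_0\otimes\mathbf a_0$ over a period is a positive multiple, of size $\approx(|g|L)^{-1/2}$, of
\begin{equation}\label{cov}
\mathbf b(x_i)\otimes\mathbf b(x_i)+o(1).
\end{equation}
We cut off all amplitudes in $L/2\le|\tau|\le L$, which causes negligible errors.

\emph{The phase.} Choose an integer $m\ne0$ and a real $k_3$ such that $(m/r,k_3)$ is within $O(1/r)$ of $k\mathbf k'$ at the center of the box. With the unfrozen mean flow, put
\[
\Theta=m\Omega+k_3W,\qquad \Psi=m\theta+k_3z+\varphi-\tau\Theta .
\]
Here $\varphi_r=kx_i+\Theta\sigma_r$, and $\varphi=0$ at the central radius. Since $\Theta_r=(m/r,k_3)\cdot g$, we obtain
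\begin{equation}\label{phase}
\nabla\Psi=k\big(\zeta+O(\eps^{\kappa-})\big),\qquad (\partial_t+U\cdot\nabla)\Psi=O(k\eps^{1-3\kappa}).
\end{equation}

\emph{Classes.} Let $\cM^\mu$ consist of the axisymmetric functions, periodic in $\sigma$ and supported in the boxes, that are $O(\eps^\mu\chi)$. Each $\partial_r$ may cost $\eps^{-\kappa}$, each $\partial_z$ or $\partial_t$ gains $\eps^{1-\kappa}$, and $\partial_\sigma$ costs nothing. After substitution of $\sigma$, a radial derivative costs $\eps^{-2\kappa-}$.

Let $\cW^\mu$ consist of the real sums of terms $ae^{ij\Psi}$, over all labels and finitely many $j\ne0$. The amplitude $a$ is independent of $\theta$, is supported in its box and slot, and obeys the same bounds with $\chi$ replaced by $\chi^{1/2}\mathcal P$. A product of elements of $\cW^\mu$ and $\cW^{\mu'}$ lies in $\cW^{\mu+\mu'}+\cM^{\mu+\mu'}$.

The dissipation acts locally on these oscillating functions, up to negligible errors. This is the standard expansion of a Fourier multiplier applied to an oscillatory function, together with non-stationary phase near frequency zero. On $ae^{ij\Psi}$ it gives $|j\nabla\Psi|^{2\alpha}ae^{ij\Psi}$, with relative corrections $\eps^{-2\kappa-}/k$. On an element of $\cM^\mu$ with zero mean in $\sigma$, we apply it to each Fourier mode in $\sigma$. The result is an element of $\cM^{\mu-5\kappa-}$ with zero mean.

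To an amplitude $\mathbf a\perp\zeta$ we associate the divergence-free wave
\[
\operatorname{curl}\Big(\frac{i\,\zeta\times\mathbf a}{jk|\zeta|^2}\,e^{ij\Psi}\Big)=\big(\mathbf a+O(\eps^{\kappa-})\mathbf a\big)e^{ij\Psi}.
\]
We add a pressure, smaller by a factor $k$, that supplies the component along $\zeta$ in \eqref{ode}. By \eqref{phase}, the equation linearized at $U$ acts on this pair as the left side of \eqref{ode}, up to a relative error $\eps^{\kappa-}$.

Because the waves are exactly divergence free, the component of their amplitudes along $\nabla\Psi$ is small. So $w\cdot\nabla w'$ has order $\mu+\mu'-2\kappa-$ for waves of orders $\mu$ and $\mu'$.

\emph{The iteration.} We look for $\tilde w=w+w^0$, where $w$ is a sum of waves and $w^0$ is axisymmetric with zero mean in $\sigma$. Let $\langle\cdot\rangle$ denote the mean in $\theta$ and $\sigma$. By Proposition \ref{mean}, the residual of $U+\tilde w$ is, up to negligible terms, $e_1+\dv e_2+e_3$. Here $e_1$ contains the nonzero harmonics, $e_3$ is axisymmetric with zero mean in $\sigma$, and
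\[
e_2=\langle\tilde w\otimes\tilde w\rangle+\bar\pi\,\mathrm{Id}-\cR ,
\]
where $\bar\pi$ is the mean part of the pressure correction.

To start, use the amplitudes $\eta_\square\,c\,\mathbf a_0$ with $j=1$. By \eqref{tensor}, \eqref{span} and \eqref{cov}, we can choose the six constants $c>0$ in each box, and $\bar\pi$, so that the covariance matches $\cR$ at the center. Each $c$ is $(\eps\chi)^{1/2}$ up to a factor $\eps^{\pm C\delta}$. We then have $w\in\cW^{1/2-}$ and, with $\mu=\kappa/2$,
\begin{equation}\label{ind}
e_1\in\cW^{1/2+\mu},\qquad e_2\in\cM^{1+\mu},\qquad e_3\in\cM^{1-3\kappa+\mu},
\end{equation}
up to negligible terms, which we set aside for good.

Assume \eqref{ind}. Assume also that $w^0\in\cM^{1-3\kappa}$ and that $w$ differs from its starting value by an element of $\cW^{1/2+\kappa/4}$. We make three corrections.

(1) Solve \eqref{ode} for each label and harmonic, with source $-e_1$. The new wave has order $\frac12+\mu-$. It leaves an error $e_1$ of order $\frac12+\mu+\kappa-$. Indeed, its interactions with $w$ and $w^0$ have relative sizes $\eps^{1/2-2\kappa-}$ and $k\eps^{1-3\kappa}$. It changes $e_2$ by order $1+\mu-$, and $e_3$ by order $1-2\kappa+\mu-$.

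(2) In each box, use \eqref{span} to write $-e_2$ as a linear combination of the six covariances of the waves $\mathbf a_0\cos\Psi$ and the identity. If $\beta$ is the coefficient belonging to a label, add the amplitude $\eta_\square\,\beta\,\mathbf a_0/(2c)$. Put the multiple of the identity, weighted by $\eta_\square^2$, into $\bar\pi$. The new wave has order $\frac12+\mu-$. Its covariance with the starting wave cancels $e_2$, and all remaining terms in $e_2$ have order $1+\mu+\kappa/4-$. The amplitude solves the homogeneous equation, so its effect on $e_1$ and $e_3$ is no worse than in (1).

(3) Add to $w^0$ the swirl $\dot w^\theta=-\partial_\sigma^{-1}e_3^\theta$ and the meridional flow with stream function $-r\sigma_r^{-1}\partial_\sigma^{-2}e_3^z$. Add the pressure $-\sigma_r^{-1}\partial_\sigma^{-1}(e_3^r-2\Omega\dot w^\theta)$. All primitives are taken with zero mean. The terms in which derivatives fall on $\sigma$ cancel $e_3$. Every other term in $e_3$ gains $\eps^{\kappa-}$. The radial velocity is smaller than the tangential one by a factor $\eps$. This correction changes $e_1$ by order $\frac12+\mu+(0.49-3\kappa)-$, and $e_2$ by order $2-6\kappa+\mu-$.

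After these three steps, \eqref{ind} holds with $\mu+\kappa/8$ in place of $\mu$, and the other assumptions persist. Summing the corrections as in Section 8 gives a negligible residual. Generation $n$ is supported in $|t|\lesssim\Lambda^{-n(2+\gamma-h)}$, which gives the last assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $u$ be as in Proposition \ref{pulses}, and let $f$ be its residual. Both vanish for $t\le-\frac12$. Since $f$ is negligible, it extends to $t>0$ as a smooth force with compact support in time.

For $t\le t_0<0$ only finitely many generations are present. So $u$ is smooth with values in $H^\infty$ for $t<0$, and it is the classical solution starting from rest at $t=-1$.

Outside any neighborhood of $\{x_\perp=0,\ z\in K\}$, only finitely many generations of pulses occur, and the filtered pieces decay rapidly. Thus $u$ stays bounded there. For $z\in K$ and $r=\ell(z,t)$ we have $|u|\gtrsim\ell^{-1-\gamma}$, and $\ell\to0$ as $t\uparrow0$. The singular set is therefore exactly $\{0\}\times K$, which has dimension $d$. A translation in time completes the proof.
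\end{proof}

\end{document}
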